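\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cl}{\mathrm{cl}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The magnetic Berezin--Li--Yau inequality]{The Berezin--Li--Yau inequality for arbitrary magnetic fields in high dimensions}
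\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in all sufficiently high dimensions the Berezin--Li--Yau inequality holds, with the semi-classical constant, for the Dirichlet Laplacian with an arbitrary magnetic field on an arbitrary open set of finite measure. In even dimensions the Riesz exponent one cannot be lowered. We also show that P\'olya's inequality holds for all magnetic fields up to a factor $1+O(d^{-1/2})$. Both results are derived from an inequality for $d$ Hermitian matrices.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the question whether a magnetic field can change the sharp constant in a semi-classical eigenvalue bound. Let $\Omega\subset\R^d$ be open and of finite measure and let $\bA\in L_{2,\loc}(\Omega,\R^d)$. We put $\bD=-i\nabla$ and write $H_\Omega(\bA)$ for the operator $(\bD-\bA)^2$ with Dirichlet boundary conditions, so that $C_0^\infty(\Omega)$ is a form core. For $\gamma\geq0$ let $\rho_{\gamma,d}$ be the smallest number such that
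\begin{equation}\label{eq:bly}
\tr\left(H_\Omega(\bA)-\mu\right)_-^\gamma\leq\rho_{\gamma,d}\,L^\cl_{\gamma,d}\,|\Omega|\,\mu^{\gamma+d/2},
\qquad L^\cl_{\gamma,d}=\frac{\Gamma(\gamma+1)}{(4\pi)^{d/2}\Gamma(\gamma+1+\frac d2)},
\end{equation}
for all $\Omega$, $\bA$ and $\mu>0$. For $\gamma=0$ the left side counts the eigenvalues below $\mu$. Weyl's law gives $\rho_{\gamma,d}\geq1$, and $\rho_{\gamma,d}$ does not increase with $\gamma$ \cite{AiLi}.

For $\bA\equiv0$ and $\gamma\geq1$, Berezin \cite{Be} and Li and Yau \cite{LiYa} proved \eqref{eq:bly} with the factor one. The case $\gamma=1$ is the physically significant one. The equality $\rho_{1,d}=1$ says that no magnetic field can bring the energy of spinless fermions in $\Omega$ below that of the free Fermi gas of the same density. This does not follow from the diamagnetic inequality, which fails for sums of eigenvalues \cite{AvHeSi}. The problem is discussed by Erd\H os, Loss and Vougalter \cite{ErLoVo} and by Frank \cite[Sec.~3]{Fr}, whose paper is the starting point of ours. The following results are available.

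\begin{enumerate}
\item Laptev and Weidl \cite{LaWe} proved that $\rho_{\gamma,d}=1$ for $\gamma\geq3/2$.
\item For \emph{homogeneous} fields the factor one at $\gamma=1$ was obtained in \cite{ErLoVo}. The local inequality behind that proof is shown there to be false for general fields.
\item For general fields, Frank, Loss and Weidl \cite{FrLoWe} bounded $\rho_{1,d}$ by an explicit number larger than one, which tends to about $1.19$ as $d\to\infty$; see also \cite[Thm.~3.1]{Fr}. The recent operator-valued inequality of Read and Schulz \cite{ReSc}, combined with the lifting argument of \cite{LaWe}, gives $\rho_{1,d}\leq2/\sqrt3$.
\item P\'olya conjectured the factor one for $\gamma=0$ and $\bA\equiv0$; see \cite{Po,TaWa} for tiling domains and for simply connected planar domains. With a magnetic field this is false, since $\rho_{\gamma,2}>1$ for all $\gamma<1$ \cite{FrLoWe}.
\end{enumerate}

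We know of no published result which determines $\rho_{1,d}$ for any $d\geq2$. Our main theorem does so for all but finitely many $d$.

\begin{theorem}\label{main}
There are absolute constants $d_0$ and $C$ such that for all $d\geq d_0$
$$
\rho_{\gamma,d}=1\quad\text{if}\ \gamma\geq1,
\qquad\qquad
\rho_{\gamma,d}\leq1+Cd^{-1/2}\quad\text{if}\ 0\leq\gamma<1 .
$$
\end{theorem}

In even dimensions $\rho_{\gamma,d}>1$ for every $\gamma<1$ (Remark \ref{sharp}), so there the range $\gamma\geq1$ is optimal. By a Legendre transform, the case $\gamma=1$ states that the eigenvalues $\lambda_j$ of $H_\Omega(\bA)$ satisfy
$$
\sum_{j=1}^N\lambda_j\geq\frac d{d+2}\left(L_{0,d}^\cl|\Omega|\right)^{-2/d}N^{1+2/d}\qquad\text{for all}\ N .
$$
By superposition it also gives $\tr\phi(H_\Omega(\bA))\leq(2\pi)^{-d}|\Omega|\int\phi(|\xi|^2)\,d\xi$ for every convex $\phi\geq0$ vanishing at infinity. This includes the sharp bound on eigenvalue sums of $\sqrt{H_\Omega(\bA)}$.

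The number $d_0$ could be computed from the proof, but we have not done so, and the argument does not reach $d=3$. Nor do we treat Lieb--Thirring inequalities with general electric potentials.

Theorem \ref{main} follows from an inequality for matrices, Theorem \ref{matrix}. A sum rule of Harrell and Stubbe \cite{HaSt} shows that the Riesz mean of order two falls short of its semi-classical value by some fraction $\delta\geq0$. It also expresses the Riesz mean of order one through $\delta$ and a positive term, which is responsible for shell effects such as Landau oscillations. We show that this term is at most $Cd^{-1/2}\delta$. The difficulty is that the bound must be \emph{linear} in $\delta$, without even a logarithmic loss, although nothing is known about the field. In Section \ref{sec:abs} we use semigroup domination to control certain smooth commutators by $\delta$. In Section \ref{sec:fermi} we pass from these to a sharp energy cut-off, with constants independent of the dimension. Section \ref{sec:mag} contains the application to $H_\Omega(\bA)$.

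Apart from \cite{HaSt}, we borrow three ideas. The replacement of a gauge field by constant matrices resembles the Eguchi--Kawai reduction \cite{EgKa}. The differential inequality in Lemma \ref{resolvent} is modelled on Mourre's method \cite{Mo}. To make the constants independent of $d$ we use free semicircular variables, in the manner of Haagerup and Pisier \cite{HaPi}.

\section{An inequality for matrices}\label{sec:abs}

The result of this section is stated in Subsection \ref{sec:absmain}. In Subsection \ref{sec:absproof} it is reduced to two propositions, the first of which is proved in Subsection \ref{sec:heat}.

\subsection{Setting and main result}\label{sec:absmain}

Let $d\geq3$ and let $X_1,\ldots,X_d$ be Hermitian $n\times n$ matrices. For $\xi\in\R^d$ we put
$$
\Pi_j=\xi_j-X_j,\qquad H=\sum_{j=1}^d\Pi_j^2 .
$$
For a matrix function $A$ of $\xi$ let $\tau(A)=\int_{\R^d}\tr A\,d\xi$ and $\|A\|_p=\tau(|A|^p)^{1/p}$. For a tuple $A=(A_j)$ let $\|A\|_2^2=\sum_j\|A_j\|_2^2$. We define
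$$
R_\gamma(\mu)=\tau\left((H-\mu)_-^\gamma\right),\qquad
R_\gamma^\cl(\mu)=n(2\pi)^dL^\cl_{\gamma,d}\,\mu^{\gamma+d/2},\qquad
\delta(\mu)=1-\frac{R_2(\mu)}{R_2^\cl(\mu)} .
$$
If the $X_j$ commute, then $R_\gamma=R_\gamma^\cl$.

\begin{theorem}\label{matrix}
There is an absolute constant $C_0$ such that for all $d\geq3$, all $X_1,\ldots,X_d$ and all $\mu>0$ one has $\delta(\mu)\geq0$ and
\begin{equation}\label{eq:matrix}
1-\delta(\mu)\leq\frac{R_1(\mu)}{R_1^\cl(\mu)}\leq1-\left(1-\frac{C_0}{\sqrt d}\right)\delta(\mu).
\end{equation}
In particular, $R_1\leq R_1^\cl$ if $d\geq C_0^2$.
\end{theorem}

Throughout, $\lesssim$ denotes an inequality up to an \emph{absolute} constant. Such a constant never depends on $d$, $n$ or the $X_j$.

\subsection{Proof of Theorem \ref{matrix}}\label{sec:absproof}

Let $E_a$ and $u_a$ be the eigenvalues and orthonormal eigenvectors of $H(\xi)$. We define a symmetric measure $\nu$ on $[0,\infty)^2$ by
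$$
\int k\,d\nu=\int_{\R^d}\sum_{j,a,b}k(E_a,E_b)\,|(u_a,\Pi_ju_b)|^2\,d\xi .
$$
Let $f\in C^1$ decay rapidly together with $f'$, and let $f[E,E']$ be its divided difference. The matrix elements of $\partial f(H)/\partial\xi_j$ are $2f[E_a,E_b](u_a,\Pi_ju_b)$. Integrating the divergence of $\tr(\Pi f(H))$ we find $d\,\tau(f(H))+2\int f[E,E']\,d\nu=0$. Since $\int f'(E)\,d\nu=\tau(Hf'(H))$, this becomes
\begin{equation}\label{eq:sumrule}
\tau\left(\tfrac d2f(H)+Hf'(H)\right)=\int\left(\frac{f'(E)+f'(E')}2-f[E,E']\right)d\nu ,
\end{equation}
which is the form that the trace identity of \cite{HaSt} takes here. The choice $f(E)=(E-\mu)_-^2$ yields
\begin{equation}\label{eq:yang}
\mu R_1(\mu)=\left(1+\tfrac d4\right)R_2(\mu)+Y(\mu),\qquad
Y(\mu):=\int_{E<\mu<E'}\frac{(\mu-E)(E'-\mu)}{E'-E}\,d\nu .
\end{equation}
As $R_2'=2R_1$ and $\mu R_1^\cl=(1+\frac d4)R_2^\cl$, we obtain
\begin{equation}\label{eq:ratio}
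-\mu\,\delta'(\mu)=\frac{2Y(\mu)}{R_2^\cl(\mu)},\qquad
\frac{R_1(\mu)}{R_1^\cl(\mu)}=1-\delta(\mu)+\frac{Y(\mu)}{(1+\frac d4)R_2^\cl(\mu)} .
\end{equation}
Moreover, $\delta(\mu)\to0$ as $\mu\to\infty$, because $H=|\xi|^2+O(|\xi|)$ for large $\xi$. Hence $\delta$ is non-increasing and non-negative (compare \cite{HaHe}), and the lower bound in \eqref{eq:matrix} holds.

By scaling the $X_j$, it suffices to prove the upper bound for one value of $\mu$. From now on we fix
$$
\lambda=\frac d2,\qquad K=H-\lambda,\qquad\partial_j=\lambda^{-1/2}\frac\partial{\partial\xi_j},\qquad
\|A\|_{H^1}^2=\|A\|_2^2+\sum_j\|\partial_jA\|_2^2 ,
$$
and we define $\epsilon\geq0$ by
\begin{equation}\label{eq:eps}
\lambda\epsilon^2=\sum_j\left\|[\Pi_j,e^{-K/2}]\right\|_{H^1}^2 .
\end{equation}

\begin{proposition}\label{smooth}
One has $\lambda\epsilon^2\lesssim\sqrt d\ \delta(\lambda)\,R_2^\cl(\lambda)$.
\end{proposition}

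\begin{proposition}\label{fermi}
One has $Y(\lambda)\lesssim\lambda\epsilon^2$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{matrix}]
The two propositions and scaling give
\begin{equation}\label{eq:ybound}
Y(\mu)\lesssim\sqrt d\ \delta(\mu)\,R_2^\cl(\mu)\qquad\text{for all}\ \mu>0 .
\end{equation}
We insert this into \eqref{eq:ratio}.
\end{proof}

\subsection{Heat kernel estimates}\label{sec:heat}

For $r\in\R^d$ let
$$
p_s(r)=(2\pi)^{-d}\int e^{i\xi\cdot r}e^{-sH(\xi)}\,d\xi,\qquad g_s(r)=(4\pi s)^{-d/2}e^{-|r|^2/4s}.
$$
In our setting the diamagnetic inequality is the operator norm bound
\begin{equation}\label{eq:diamag}
\|p_s(r)\|\leq g_s(r).
\end{equation}
Indeed, $e^{-s\Pi_j^2}$ is a Gaussian average of the unitaries $e^{-iy\xi_j}e^{iyX_j}$. Therefore each Trotter approximation of $e^{-sH}$ is the Fourier transform of an operator-valued measure dominated by $g_s$, and \eqref{eq:diamag} follows in the limit. The argument applies equally to bounded self-adjoint $X_j$ in any Hilbert space.

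\begin{proof}[Proof of Proposition \ref{smooth}]
In this proof $|\cdot|$ is the Hilbert--Schmidt norm of a matrix or of a tuple of matrices. We put $m_s=p_s/g_s$ and
$$
\zeta(t)=1-n^{-1}\tr m_t(0)=1-n^{-1}(t/\pi)^{d/2}\,\tau(e^{-tH}).
$$

\emph{Step 1.} With $\nabla_X=\nabla_r-iX$ one has $\frac\partial{\partial s}p_s=\nabla_X^2p_s$, and therefore
$$
\left(\tfrac\partial{\partial s}-\Delta_r\right)\left(g_s|m_s|^2\right)=-2g_s|\nabla_Xm_s|^2 .
$$
We integrate this against $g_{t-s}$. By \eqref{eq:diamag} we have $|m_s|^2\leq n$, which justifies the integration by parts and bounds the contribution from $s=0$. Thus
$$
2\int_0^t\!\!\int g_sg_{t-s}|\nabla_Xm_s|^2\,dr\,ds\leq g_t(0)\left(n-\tr m_t(0)^2\right)\leq2n\,g_t(0)\,\zeta(t).
$$
From $m_s(-r)=m_s(r)^*$ we get $-i[X,m_s(r)]=(\nabla_Xm_s)(r)+(\nabla_Xm_s)(-r)^*$. Hence
\begin{equation}\label{eq:duhamel}
\int_0^t\!\!\int g_sg_{t-s}\,|[X,m_s]|^2\,dr\,ds\leq4n\,g_t(0)\,\zeta(t).
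\end{equation}

\emph{Step 2.} By the Schwarz inequality and Plancherel's theorem, the left side of \eqref{eq:duhamel} is at least
\begin{align*}
&\int_0^t\!\!\int\sum_j\tr\left([X_j,p_s]^*[X_j,p_{t-s}]\right)dr\,ds\\
&\qquad=(2\pi)^{-d}\int\left(t\big(e^{-tE}+e^{-tE'}\big)-2\,\frac{e^{-tE}-e^{-tE'}}{E'-E}\right)d\nu
=2n\,g_t(0)\,t\zeta'(t).
\end{align*}
The last equality is \eqref{eq:sumrule} with $f(E)=e^{-tE}$. Consequently $\zeta(t)/t^2$ is non-increasing.

The formula $e^{-tE}=\frac{t^3}2\int_0^\infty(E-\mu)_-^2e^{-t\mu}\,d\mu$ shows that $\zeta(t)=\int_0^\infty\delta(\mu)\pi_t(\mu)\,d\mu$, where $\pi_t$ is the probability density proportional to $\mu^{\lambda+2}e^{-t\mu}$. For $\mu\leq\lambda$ one has $\pi_{1/2}/\pi_1=2^{-\lambda-3}e^{\mu/2}\leq1/8$, and for $\mu\geq\lambda$ one has $\delta(\mu)\leq\delta(\lambda)$. So $\frac14\zeta(1)\leq\zeta(\frac12)\leq\delta(\lambda)+\frac18\zeta(1)$, that is,
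\begin{equation}\label{eq:zeta}
\zeta(1)\leq8\,\delta(\lambda).
\end{equation}

\emph{Step 3.} We apply the Leibniz rule to $p_{1/2}=p_s*p_{1/2-s}$, average over $s$ and use \eqref{eq:diamag}. This gives
$|[X,p_{1/2}]|\leq4\int_0^{1/2}(g_s|[X,m_s]|)*g_{1/2-s}\,ds$, and so by the Schwarz inequality
$$
|[X,p_{1/2}]|^2\leq8g_{1/2}\int_0^{1/2}\left(g_s|[X,m_s]|^2\right)*g_{1/2-s}\,ds .
$$
Let $t=1+1/d$. We multiply by
$$
g_{t-1/2}/g_{1/2}=(1+2/d)^{-d/2}e^{|r|^2/(d+2)}\gtrsim1+|r|^2/\lambda
$$
and integrate. By \eqref{eq:duhamel}, \eqref{eq:zeta} and $\zeta(t)\leq t^2\zeta(1)$,
$$
\lambda\epsilon^2=e^\lambda(2\pi)^d\int\left(1+|r|^2/\lambda\right)|[X,p_{1/2}]|^2\,dr\lesssim e^\lambda n\pi^{d/2}\delta(\lambda).
$$
Finally, $e^\lambda n\pi^{d/2}/R_2^\cl(\lambda)=\frac12e^\lambda\lambda^{-\lambda-2}\Gamma(\lambda+3)\lesssim\sqrt d$ by Stirling's formula.
\end{proof}

\section{Commutator estimates at the Fermi level}\label{sec:fermi}

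This section is devoted to Proposition \ref{fermi}. The quantity $Y(\lambda)$ receives a contribution from each dyadic energy window $|K|\leq\theta$, and these have to be summed. We shall introduce a velocity $a$ and a force $F=i[a,K]$. In Subsections \ref{sec:res} and \ref{sec:scales} we control the part of the force which is strong on the scale $\theta$. The weak part is handled in Subsections \ref{sec:parts} and \ref{sec:fermiproof} by an integration by parts in $\xi$.

\subsection{Preliminaries}

The letters $b,b'$ stand for functions of $K$ with norm $\lesssim1$, which may change from one occurrence to the next. We write $\|\cdot\|_\infty$ for the supremum over $\xi$ of the operator norm, and for a tuple we put
$$
\|A\|_\infty^2=\max\Big\{\Big\|\sum A_k^*A_k\Big\|_\infty,\ \Big\|\sum A_kA_k^*\Big\|_\infty\Big\}.
$$
We shall often use $\|\sum A_kZ_k\|_2\leq\|\sum A_kA_k^*\|_\infty^{1/2}\|Z\|_2$ and its adjoint form. Define the Hermitian matrix functions
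$$
c=e^{-K^2},\qquad a_k=\lambda^{-1/2}c\,\Pi_kc,\qquad F_k=i[a_k,K].
$$

\begin{lemma}\label{prelim}
\begin{enumerate}
\item[(a)] The tuples $(a_k)$, $(\partial_kc)$, $(\partial_la_k)_{k,l}$ and the function $\sum_k\partial_ka_k$ satisfy $\|\cdot\|_\infty\lesssim1$.
\item[(b)] One has $\sum_ka_k^2=1+Kb+\cE$ and $\lambda^{-1/2}c^2\Pi_k=a_k+\cE_k$, where $\|\cE\|_2\lesssim\epsilon$ and $\|(\cE_k)\|_2\lesssim\epsilon$.
\item[(c)] One has $\|F\|_{H^1}\lesssim\epsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varrho=(K-i)^{-1}$, so that $\|(\lambda+H)^{1/2}\varrho\|_\infty^2\lesssim\lambda$. Given a Schwartz function $f$, write $f(K)=\varrho\tilde f(K)\varrho$ and represent $\tilde f$ by its Fourier transform. Duhamel's formula shows that $\partial f(K)/\partial\xi_j$ is a superposition of terms $b\varrho\Pi_j\varrho b'$, whose total weight is bounded by a Schwartz seminorm $C_f$ of $f$. Since $\sum_j\|\Pi_j\psi\|^2=\|H^{1/2}\psi\|^2$, we get
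\begin{equation}\label{eq:schwartz}
\sum_j\|(\lambda+H)^{1/2}(\partial_jf(K))\psi\|^2\lesssim C_f^2\,\lambda\|\psi\|^2\qquad\text{for all}\ \psi\in\mathbb C^n .
\end{equation}
Part (a) follows from this, from $\sum a_k^2\leq c^2H/\lambda\lesssim1$ and from
$$
\partial_la_k=\lambda^{-1}\delta_{kl}c^2+\lambda^{-1/2}(\partial_lc)\Pi_kc+\lambda^{-1/2}c\,\Pi_k\partial_lc .
$$

If $|f'(x)|\lesssim e^{-x/2}$, then a comparison of matrix elements with those in \eqref{eq:eps} gives $\|[\Pi,f(K)]\|_2\lesssim\lambda^{1/2}\epsilon$. This proves (b) with $\cE=\lambda^{-1}\sum c\,\Pi_k[c^2,\Pi_k]c$, $1+Kb=c^4H/\lambda$ and $\cE_k=\lambda^{-1/2}c[c,\Pi_k]$.

For (c) we use the integral representation of the logarithm to write
$$
F_k=-2i\lambda^{-1/2}\int_0^\infty f_u(K)\,[\Pi_k,e^{-K/2}]\,f_u(K)\,du,\qquad f_u(x)=\frac{e^{-x^2}}{e^{-x/2}+u}.
$$
The functions $(1+u)f_u$ form a bounded set in Schwartz space, so (c) follows from \eqref{eq:eps} and \eqref{eq:schwartz}.
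\end{proof}

We need to treat the tuple $F$ as a single self-adjoint operator without losing a power of $d$. Let $\ell_k$ be the creation operators on the full Fock space over $\mathbb C^d$ and let $\mathsf s_k=\ell_k+\ell_k^*$. The vacuum state is a faithful normal trace on the von Neumann algebra generated by the $\mathsf s_k$, and the $\mathsf s_k$ are orthonormal for this trace \cite{VoDyNi}. From now on our functions of $\xi$ may take values in the tensor product of the $n\times n$ matrices with finitely many copies of this algebra, and $\tau$ includes the vacuum traces. H\"older's inequality, the variational principle and Jensen's trace inequality remain valid in this setting \cite{FaKo,BrKo}.

For a tuple $A$ we put $A^\sharp=\sum_kA_k\otimes\mathsf s_k$, using a new tensor factor. Since $\ell_k^*\ell_l=\delta_{kl}$,
\begin{equation}\label{eq:free}
\|A^\sharp\|_2=\|A\|_2,\qquad\|A^\sharp\|_\infty\leq2\|A\|_\infty,\qquad\tau(A^\sharp Z^\sharp)=\sum_k\tau(A_kZ_k).
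\end{equation}
We write $\bF=F^\sharp=i[a^\sharp,K]$. Its norms do not depend on which tensor factor is used.

Below, $\theta$, $s$ and $\kappa$ denote \emph{dyadic} numbers, that is, integer powers of two, and sums over these letters run over dyadic values. For $\vartheta>0$ let
$$
G_\vartheta=(K-i\vartheta)^{-1},\qquad w_\theta=\theta|G_\theta|,\qquad P_s=\chi_{[-s,s]}(K),\qquad A^{(s)}=P_sAP_s .
$$
Cutting the spectrum of $K$ into dyadic shells we can write
\begin{equation}\label{eq:shells}
G_\vartheta=\sum_{s\geq\vartheta}s^{-1}b_sP_s,\qquad\|b_s\|_\infty\leq2 ,
\end{equation}
with functions $b_s$ of $K$. Because $\bF$ is the commutator of $K$ with a bounded operator,
\begin{equation}\label{eq:apriori}
\|\bF^{(s)}\|_\infty\lesssim s .
\end{equation}
We measure the strong part of the force by
$$
\alpha(s)=s\,\big\|s^{-1}\bF^{(s)}\big\|_{5/2}^{5/2},\qquad
B(\theta)=\theta\epsilon^2+\sum_{s\geq\theta}(\theta/s)^{1/4}\alpha(s)\quad\text{for}\ \theta\leq1 ,
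$$
and we put $B(\theta)=0$ for $\theta>1$. By \eqref{eq:apriori}, $\alpha(s)\lesssim\min\{s\,\tau(P_s),\epsilon^2/s\}$. Hence
\begin{equation}\label{eq:finite}
\Sigma:=\sum_s\alpha(s)<\infty\qquad\text{and}\qquad\sum_\theta B(\theta)\lesssim\epsilon^2+\Sigma .
\end{equation}

\subsection{A resolvent estimate}\label{sec:res}

If $X=0$, the next lemma is the Sobolev trace inequality on the sphere $|\xi|^2=\lambda$.

\begin{lemma}\label{resolvent}
For all $W\in H^1\cap L_\infty$, all $\theta$ and all $0<\sigma\leq1$,
$$
\|w_\theta W\|_2^2\lesssim\theta\left(\sigma^{-1}\|W\|_2^2+\sigma\|W\|_{H^1}^2\right)+\theta^{-1}B(\theta)\|W\|_\infty^2 .
$$
\end{lemma}

\begin{proof}
We may assume that $\theta<\sigma$. For $\vartheta\geq\theta$ let $G=G_\vartheta$ and
$$
x=\|GW\|_2,\qquad y=\|G^*FG^*W\|_2,\qquad I(\vartheta)=\vartheta x^2=\im\tau(W^*GW).
$$
Then $I'=\re\tau(W^*G^2W)$ and $I(\vartheta)\leq\vartheta^{-1}\|W\|_2^2$. In particular, $J:=\sup_{\vartheta\geq\theta}I(\vartheta)^{1/2}$ is finite. We have
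\begin{equation}\label{eq:rules}
c(\partial_kG)c=-2Ga_kG,\qquad a_kG=Ga_k+iGF_kG .
\end{equation}
These relations and Lemma \ref{prelim}(b) imply, with summation over $k$,
\begin{align*}
a_k\partial_k(cGc)={}&-2G(1+Kb+\cE)G+Ga_kc\,\partial_kc+a_k(\partial_kc)cG\\
&+iGF_kG\,(c\,\partial_kc-2a_kG).
\end{align*}
On the other hand, an integration by parts and the second relation in \eqref{eq:rules} show that $|\tau(W^*a_k\partial_k(cGc)W)|\lesssim(x+y)\|W\|_{H^1}$. Therefore
\begin{equation}\label{eq:ode}
|I'(\vartheta)|\lesssim(x+y)\|W\|_{H^1}+x\left(y+\vartheta^{-1}\epsilon\|W\|_\infty\right).
\end{equation}

To estimate $y$ we form $\bF$ with a tensor factor on which $W$ does not act. By \eqref{eq:shells},
$$
y\lesssim\sum_{s,s'\geq\vartheta}(ss')^{-1}\big\|\bF^{(\max\{s,s'\})}\,b_{s'}^*P_{s'}W\big\|_2 .
$$
Let $0<\eta\leq1$ and split each $\bF^{(s)}$ spectrally at the absolute value $\eta\theta$. For the lower part we use its operator norm and $\|P_{s'}W\|_2^2\leq2s'J^2$. The upper part has $\|\cdot\|_2$-norm at most $(\eta\theta)^{-1/4}s^{3/4}\alpha(s)^{1/2}$. Put $\Lambda=\theta^{-1}B(\theta)^{1/2}\|W\|_\infty$. Since $\sum_{s\geq\theta}(\theta/s)^{1/4}\alpha(s)^{1/2}\lesssim B(\theta)^{1/2}$, we arrive at
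$$
y+\vartheta^{-1}\epsilon\|W\|_\infty\lesssim\eta\,\theta\,\vartheta^{-3/2}J+\eta^{-1/4}\theta^{1/2}\vartheta^{-1}\Lambda .
$$
We insert this and $x\leq\vartheta^{-1/2}J$ into \eqref{eq:ode} and integrate over $[\theta,\sigma]$. The result is
$$
J^2\lesssim\sigma^{-1}\|W\|_2^2+\sigma^{1/2}\|W\|_{H^1}\left(J+\eta^{-1/4}\Lambda\right)+\eta J^2+\eta^{-1/4}\Lambda J .
$$
Taking for $\eta$ a small absolute constant we obtain $J^2\lesssim\sigma^{-1}\|W\|_2^2+\sigma\|W\|_{H^1}^2+\Lambda^2$. Since $\|w_\theta W\|_2^2=\theta I(\theta)$, the lemma follows.
\end{proof}

\subsection{Summation over scales}\label{sec:scales}

Fix an even $\phi\in C_0^\infty$, $\phi\geq 0$, supported in $\{\frac12<|x|<2\}$ and with $\sum_\kappa\phi(x/\kappa)^2=1$ for $x\neq0$. We decompose the force according to its size, putting
$$
\phi_\kappa=\phi(\bF/\kappa),\qquad\bF_\kappa=\bF\phi_\kappa^2,\qquad\bF_{\geq\kappa}=\sum_{\kappa'\geq\kappa}\bF_{\kappa'},\qquad
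\epsilon_\kappa^2=\kappa^2\|\phi_\kappa\|_{H^1}^2+\|\bF_\kappa\|_{H^1}^2 ,
$$
and $\bF_{\geq0}=\bF$. For smooth $f$, the derivative $\partial_jf(\bF)$ is obtained from $\partial_j\bF$ by applying the divided difference $f[x,y]$, with $x$ and $y$ replaced by left and right multiplication by $\bF$. The functions $\kappa\phi(x/\kappa)$ and $x\phi(x/\kappa)^2$ are uniformly Lipschitz, and for given $(x,y)$ their divided differences vanish for all but four $\kappa$. Hence Lemma \ref{prelim}(c) implies
\begin{equation}\label{eq:levels}
\sum_\kappa\epsilon_\kappa^2\lesssim\epsilon^2,\qquad\|\bF_{\geq\kappa}\|_{H^1}\lesssim\epsilon .
\end{equation}

\begin{lemma}\label{scales}
There are an absolute dyadic constant $M\geq1$ and numbers $\beta(\theta)\geq B(\theta)$ with $\sum_\theta\beta(\theta)\lesssim\epsilon^2$ such that for $\kappa\leq\theta/M$, including $\kappa=0$,
$$
\|w_\theta\bF_{\geq\kappa}w_\theta\|_3^3\lesssim\theta^2\beta(\theta),\qquad
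\|w_\theta\bF_{\geq\kappa}w_\theta\|_2^2\lesssim\theta\Big(\beta(\theta)+\sum_{\kappa\leq\kappa'\leq\theta}\epsilon_{\kappa'}^2\Big).
$$
\end{lemma}

\begin{proof}
For the moment $M\geq1$ is an arbitrary dyadic number, and implicit constants do not depend on it. Lemma \ref{resolvent} with $\sigma=1$ gives
\begin{equation}\label{eq:mass}
\|P_s\phi_\kappa\|_2^2\lesssim s\kappa^{-2}\epsilon_\kappa^2+s^{-1}B(s).
\end{equation}
By \eqref{eq:finite} and \eqref{eq:levels}, the positive operator $Z=\sum_\kappa2\kappa P_{M\kappa}\phi_\kappa^2P_{M\kappa}$ therefore satisfies
$$
\tau(Z)\lesssim M\epsilon^2+M^{-1}\Sigma .
$$
For $\kappa\leq s/M$ write $s^{-1}\bF_{\geq\kappa}^{(s)}=T^++T^-$ with $T^+=s^{-1}\bF^{(s)}_{\geq s/M}$. Then $\|T^-\|_\infty\leq1$. Using this for $\kappa=0$ together with \eqref{eq:apriori} we see that $\|T^+\|_\infty\lesssim1$. Moreover $\pm T^+\leq s^{-1}P_sZP_s$, so by the variational principle the distribution function of $|T^+|$ is at most twice that of $Z/s$. Hence
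\begin{equation}\label{eq:tplus}
s\|T^+\|_2^2\lesssim z(s):=s\,\tau\left(\min\{Z/s,1\}^2\right),\qquad\text{and}\qquad\sum_sz(s)\lesssim\tau(Z).
\end{equation}
For $T^-$ we use Jensen's inequality $\|P_sAP_s\|_p^p\leq\tau(P_s|A|^p)$ and \eqref{eq:mass}. For $2\leq p\leq3$ this gives
\begin{equation}\label{eq:tminus}
s\|T^-\|_p^p\lesssim\sum_{\kappa\leq\kappa'<s/M}(\kappa'/s)^{p-2}\epsilon_{\kappa'}^2+M^{-p}B(s).
\end{equation}
We take $\kappa=0$ and $p=5/2$ and sum over $s$. It follows that $\Sigma\lesssim M\epsilon^2+M^{-1}\Sigma$. Since $\Sigma$ is finite, a sufficiently large absolute $M$ yields $\Sigma\lesssim\epsilon^2$. We fix such an $M$ and define
$$
\tilde\alpha(s)=z(s)+B(s)+\sum_{\kappa\leq s}\frac\kappa s\,\epsilon_\kappa^2,\qquad
\beta(\theta)=\sum_{s\geq\theta}(\theta/s)^{1/2}\tilde\alpha(s).
$$
Then $\sum\beta(\theta)\lesssim\sum\tilde\alpha(s)\lesssim\epsilon^2$. By \eqref{eq:shells}, $\|w_\theta Aw_\theta\|_p\lesssim\theta\sum_{s\geq\theta}\|s^{-1}A^{(s)}\|_p$, and so by H\"older's inequality
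$$
\|w_\theta Aw_\theta\|_p^p\lesssim\theta^{p-1}\sum_{s\geq\theta}(\theta/s)^{1/2}\,s\,\|s^{-1}A^{(s)}\|_p^p,\qquad p=2,3 .
$$
Both assertions now follow from \eqref{eq:tplus} and \eqref{eq:tminus}. For $p=2$ the levels $\kappa'>\theta$ contribute $\theta\sum_{\kappa'>\theta}(\theta/\kappa')^{1/2}\epsilon_{\kappa'}^2\leq\theta\beta(\theta)$, up to a constant.
\end{proof}

\subsection{An integration by parts}\label{sec:parts}

Fix $\theta\leq1$ and $\vartheta\in[\theta,2\theta)$ and abbreviate $w=w_\theta$, $G=G_\vartheta$. Consider
\begin{equation}\label{eq:fg}
f(x)=\frac{\vartheta^3x}{(x^2+\vartheta^2)^2},\qquad g(x)=\frac{\vartheta^4}{(x^2+\vartheta^2)^2}.
\end{equation}
We write $f,f',g,g'$ also for the corresponding functions of $K$, and define the symmetric bilinear form
$$
\cB_\vartheta(U,V)=\tau\left(f'UgV+fUg'V+g'UfV+gUf'V\right).
$$
Both $f$ and $g$ are linear combinations of products of three or four factors $\vartheta G$, $\vartheta G^*$, and each such factor has the form $bw$. In particular,
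\begin{equation}\label{eq:trivial}
|\cB_\vartheta(U,V)|\lesssim\theta^{-1}\|wUw\|_2\|wVw\|_2 ,
\end{equation}
and the same bound holds for each of the four terms. We can do better if the first argument lies in the range of the operator
$$
\cL U=\lambda^{-1}\sum_k\{\Pi_k,\{\Pi_k,U\}\},
$$
where $\{\cdot,\cdot\}$ is the anticommutator.

\begin{lemma}\label{parts}
Let $U,V\in H^1\cap L_\infty$ be self-adjoint, with $\cL U\in L_2$. Put $U_k=\{a_k,U\}$ and $\bU=(U_k)^\sharp$. Then $\|\bU\|_\infty\lesssim\|U\|_\infty$, $\|\bU\|_{H^1}\lesssim\|U\|_{H^1}$ and
\begin{align*}
|\cB_\vartheta(\cL U,V)|\lesssim{}&\theta^{-2}\|w\bF w\|_3\|w\bU\|_3\|wVw\|_3+\|w\bU\|_2\|V\|_{H^1}\\
&+\left(\|U\|_{H^1}+\|\cL U\|_2+\theta^{-1}\epsilon\|U\|_\infty\right)\|wVw\|_2 .
\end{align*}
\end{lemma}

\begin{proof}
The bounds on $\bU$ follow from Lemma \ref{prelim}(a) and \eqref{eq:free}. We estimate the first two terms of $\cB_\vartheta$; for the other two, exchange $f$ and $g$. Repeated indices are summed. We expand the identity
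\begin{equation}\label{eq:div}
\tau\left(\partial_k\left(cfc\;U_k\;cgc\;V\right)\right)=0 .
\end{equation}
If the derivative falls on $U_k$ or on one of the two factors $c$ next to it, the resulting term is $\lesssim\|U\|_{H^1}\|wVw\|_2$. If it falls on $V$ or on one of the other two factors $c$, the term is $\lesssim\|w\bU\|_2\|V\|_{H^1}$.

There remain the terms containing $c(\partial_kf)c$ and $c(\partial_kg)c$. The relations \eqref{eq:rules} hold also for $G^*$. Thus, if each of $G_1,\ldots,G_m$ equals $G$ or $G^*$,
$$
c\,\partial_k(G_1\cdots G_m)\,c=-2\sum_{j=1}^mG_1\cdots G_j\,a_k\,G_j\cdots G_m .
$$
We commute $a_k$ to the far right in the case of $f$, and to the far left in the case of $g$. Then $c(\partial_kf)c-2f'a_k$ is a sum of boundedly many terms $\theta^{-2}bw^2F_kwb'$, and $c(\partial_kg)c-2a_kg'$ is such a sum of terms $\theta^{-2}bwF_kw^2b'$. Here $b$ and $b'$ do not depend on $k$. By the last formula in \eqref{eq:free} and H\"older's inequality, these terms contribute $\lesssim\theta^{-2}\|w\bF w\|_3\|w\bU\|_3\|wVw\|_3$ to \eqref{eq:div}. We have thus bounded
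\begin{equation}\label{eq:mainterm}
\tau\left(f'\,(2a_kU_kc^2)\,gV\right)+\tau\left(f\,(2c^2U_ka_k)\,g'V\right)
\end{equation}
by the right side of the asserted inequality.

It remains to replace the two brackets in \eqref{eq:mainterm} by $\cL U$. Write $A\equiv A'$ if $A-A'=KZ_1+Z_2K+Z_3$ with
$$
\|Z_1\|_2+\|Z_2\|_2\lesssim\|U\|_2+\|\cL U\|_2,\qquad\|Z_3\|_2\lesssim\epsilon\|U\|_\infty .
$$
Since $\|wK\|_\infty\leq\theta$, the bound \eqref{eq:trivial} shows that such differences are admissible. Both $c^2$ and $c^2H/\lambda$ have the form $1+Kb$. By Lemma \ref{prelim}(b),
$$
\lambda^{-1}c^2\Pi_kU\Pi_kc^2=a_kUa_k+a_kU\cE_k^*+\cE_kU\lambda^{-1/2}\Pi_kc^2\equiv a_kUa_k .
$$
Hence $\cL U\equiv c^2(\cL U)c^2\equiv2U+2a_kUa_k$. By the formula for $\sum a_k^2$ in Lemma \ref{prelim}(b), the last expression is $\equiv2a_kU_kc^2$ and also $\equiv2c^2U_ka_k$.
\end{proof}

The operator $\cL$ degenerates on transitions which reverse the velocity. These are the transitions behind the Kohn anomaly of the Fermi gas, and for $d=1$ they produce a logarithmic divergence. For $d\geq3$ we control them by a second use of semigroup domination.

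\begin{lemma}\label{hardy}
For $N>0$ and $S\in H^1\cap L_\infty$,
$$
\|e^{-N\cL}S\|_\infty\leq\|S\|_\infty,\qquad\|e^{-N\cL}S\|_{H^1}\lesssim\|S\|_{H^1},\qquad\|e^{-N\cL}S\|_2\lesssim N^{-1/2}\|S\|_{H^1}.
$$
\end{lemma}

\begin{proof}
The semigroup generated by $-\{\Pi_k,\cdot\}^2$ is a Gaussian average of the isometries $S\mapsto e^{iy\Pi_k}Se^{iy\Pi_k}$. Trotter's formula gives the first bound.

Next, $\cL=\frac4\lambda\sum(\xi_k-\tilde X_k)^2$, where the operators $\tilde X_k=\frac12\{X_k,\cdot\}$ are bounded and self-adjoint in the trace inner product. Let $u(r)$ be the corresponding norm of the inverse Fourier transform of $S$ at the point $r$, and let $v$ be the Fourier transform of $u$. Then $\|v\|=\|S\|_2$ and $\|\nabla v\|=\|\nabla_\xi S\|_2$ in $L_2(\R^d)$. By \eqref{eq:diamag} the inverse Fourier transform of $e^{-N\cL}S$ is dominated by $g_t*u$, where $t=4N/\lambda$. So by Plancherel's theorem
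\begin{align*}
\|e^{-N\cL}S\|_2&\leq\|e^{-t|\xi|^2}v\|\leq\min\left\{\|v\|,\ t^{-1/2}\||\xi|^{-1}v\|\right\},\\
\|\nabla_\xi e^{-N\cL}S\|_2&\leq\|\nabla(e^{-t|\xi|^2}v)\|\leq\|\nabla v\|+\||\xi|^{-1}v\| .
\end{align*}
Hardy's inequality gives $\||\xi|^{-1}v\|\leq\frac2{d-2}\|\nabla v\|\lesssim\lambda^{-1/2}\|S\|_{H^1}$, and the other two bounds follow.
\end{proof}

\subsection{Proof of Proposition \ref{fermi}}\label{sec:fermiproof}

\emph{Step 1.} We use the definition of $\cB_\vartheta$ for all $\vartheta>0$ and claim that
\begin{equation}\label{eq:claim}
\int_0^\infty|\cB_\vartheta(\bF,\bF)|\,\frac{d\vartheta}\vartheta\lesssim\epsilon^2 .
\end{equation}
For $\vartheta\geq1/M$ the bound $|\cB_\vartheta(\bF,\bF)|\lesssim\epsilon^2/\vartheta$ suffices. So let $\theta<1/M$ and $\vartheta\in[\theta,2\theta)$. For $\theta^2<\kappa\leq\theta/M$ we put
$$
S_\kappa=\bF_\kappa,\qquad e(\theta,\kappa)=\beta(\theta)+\sum_{\kappa\leq\kappa'\leq\theta}\epsilon_{\kappa'}^2 .
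$$
For $\kappa=\theta^2$ we collect all remaining levels and put $S_\kappa=\bF-\bF_{\geq2\kappa}$ and $e(\theta,\kappa)=\epsilon^2$. With $V_\kappa=S_\kappa+2\bF_{\geq2\kappa}$ we have
\begin{equation}\label{eq:split}
\cB_\vartheta(\bF,\bF)=\cB_\vartheta(\bF_{\geq\theta/M},\bF_{\geq\theta/M})+\sum_{\theta^2\leq\kappa<\theta/M}\cB_\vartheta(S_\kappa,V_\kappa).
\end{equation}
By \eqref{eq:trivial} and Lemma \ref{scales} the first term is $\lesssim e(\theta,\theta/M)$.

Consider one term of the sum and drop the index $\kappa$. By \eqref{eq:levels} and Lemma \ref{scales} we have $B(\theta)\lesssim e\lesssim\epsilon^2$ and
\begin{gather*}
\|S\|_\infty\lesssim\kappa,\qquad\|S\|_{H^1}^2\lesssim e,\qquad\|V\|_{H^1}\lesssim\epsilon,\\
\|wVw\|_2^2\lesssim\theta e,\qquad\|wVw\|_3^3+\|w\bF w\|_3^3\lesssim\theta^2e .
\end{gather*}
Let $N=(\theta/\kappa)^{1/6}$, so that $1\leq N\leq\theta^{-1/6}$, and write
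$$
S=\cL U+S',\qquad U=\int_0^Ne^{-t\cL}S\,dt,\qquad S'=e^{-N\cL}S .
$$
Lemma \ref{hardy} and Lemma \ref{resolvent} with $\sigma=N^{-1/2}$ give $\|wS'\|_2^2\lesssim\theta e\,(N^{-1/2}+\kappa^2/\theta^2)$. Hence, by \eqref{eq:trivial},
$$
|\cB_\vartheta(S',V)|\lesssim(\kappa/\theta)^{1/24}e .
$$
Moreover, $\|U\|_\infty\lesssim N\kappa$, $\|U\|_{H^1}^2\lesssim N^2e$ and $\|\cL U\|_2^2\lesssim e$. Lemma \ref{resolvent} with $\sigma=1$ gives $\|w\bU\|_2^2\lesssim N^2\theta e$, and therefore $\|w\bU\|_3^3\lesssim N^3\kappa\theta e$. Now Lemma \ref{parts} yields
$$
|\cB_\vartheta(\cL U,V)|\lesssim N(\kappa/\theta)^{1/3}e+N\theta^{1/2}\epsilon^2\leq(\kappa/\theta)^{1/6}e+\theta^{1/3}\epsilon^2 .
$$
Inserting these bounds into \eqref{eq:split} we find
$$
|\cB_\vartheta(\bF,\bF)|\lesssim\theta^{1/3}\log(1/\theta)\,\epsilon^2+\sum_{\theta^2\leq\kappa\leq\theta/M}(\kappa/\theta)^{1/24}e(\theta,\kappa).
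$$
We sum over $\theta<1/M$. For fixed $\kappa'$, the sum of $(\kappa/\theta)^{1/24}$ over all pairs with $\kappa\leq\kappa'\leq\theta$ is bounded. Hence the total is $\lesssim\epsilon^2+\sum\beta(\theta)+\sum\epsilon_{\kappa'}^2\lesssim\epsilon^2$, which proves \eqref{eq:claim}.

\emph{Step 2.} For the functions \eqref{eq:fg} and $x\neq y$ an elementary integration gives
$$
\Theta(x,y):=\int_0^\infty\big(f(x)g(y)+g(x)f(y)\big)\frac{d\vartheta}\vartheta=\frac\pi4\,\frac{x+y}{|x|+|y|}\left(1+\frac{|xy|}{(|x|+|y|)^2}\right).
$$
In terms of $u=(x+y)/|x-y|$, this equals $\frac\pi{16}u(5-u^2)$ if $|u|\leq1$ and $\frac\pi{16}(5-u^{-2})\sgn u$ if $|u|\geq1$. Thus the sum $\Theta_x+\Theta_y$ of the partial derivatives is non-negative, and it is $\gtrsim|x-y|^{-1}$ if $xy<0$. With $x=E-\lambda$ and $y=E'-\lambda$,
$$
\int_0^\infty\cB_\vartheta(\bF,\bF)\,\frac{d\vartheta}\vartheta=\lambda^{-1}\int e^{-2x^2-2y^2}(x-y)^2\,(\Theta_x+\Theta_y)\,d\nu .
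$$
Fubini's theorem applies because the $\vartheta$-integral of the absolute value of the differentiated integrand is $\lesssim(|x|+|y|)^{-1}$. By \eqref{eq:claim}, therefore,
$$
\int_{-1\leq x<0<y\leq1}(y-x)\,d\nu\lesssim\lambda\epsilon^2 .
$$
On this region the integrand $|xy|/(y-x)$ of $Y(\lambda)$ is at most $y-x$. On the rest of $\{x<0<y\}$ we have $y-x\geq1$, and so
$$
\frac{|xy|}{y-x}\leq|x|\lesssim\big(e^{-x/2}-e^{-y/2}\big)^2 .
$$
By \eqref{eq:eps} the $\nu$-integral of the right side is at most $\lambda\epsilon^2$. This completes the proof of Proposition \ref{fermi}, and with it that of Theorem \ref{matrix}. \qed

\section{Semi-classical estimates for magnetic Laplacians}\label{sec:mag}

\subsection{From matrices to magnetic fields}

The link between the two settings is the following lemma.

\begin{lemma}\label{transfer}
Let $\gamma\geq0$. If $R_\gamma\leq\rho R_\gamma^\cl$ for all $d$-tuples of Hermitian matrices, then $\rho_{\gamma,d}\leq\rho$.
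\end{lemma}

\begin{proof}
Let $\lambda_1\leq\ldots\leq\lambda_N$ be the eigenvalues of $H_\Omega(\bA)$ below $\mu$, and let $0<\eta<1$. There are orthonormal $u_1,\ldots,u_N\in C_0^\infty(\Omega)$ such that the $j$-th eigenvalue of the form $\|(\bD-\bA)u\|^2$ on their span is less than $\lambda_j+\eta$ for each $j$. This remains true if we replace $\Omega$ by a smooth bounded open subset containing the supports, and $\bA$ by a suitable bounded truncation.

Let $P$ be the spectral projection of the Dirichlet Laplacian $-\Delta_\Omega$ for the interval $[0,\Lambda^2)$. We consider the Hermitian matrices $X_j=P(D_j-A_j)P$ on its range. By Weyl's law their size is $n=(1+o(1))(2\pi)^{-d}\omega_d|\Omega|\Lambda^d$ as $\Lambda\to\infty$, where $\omega_d$ is the volume of the unit ball. For $\psi$ in the range of $P$,
$$
(\psi,H(\xi)\psi)\leq\|(\bD-\bA-\xi)\psi\|^2 .
$$
Let $|\xi|^2\leq(1-\eta)\Lambda^2$ and $v_j=e^{i\xi\cdot x}u_j$. Then $\|(-\Delta-|\xi|^2)^2v_j\|=O(\Lambda^2)$, while $-\Delta_\Omega-|\xi|^2\geq-\eta\Delta_\Omega\geq\eta\Lambda^2$ on the range of $1-P$. Hence
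$$
\Lambda\|(1-P)v_j\|+\|\nabla(1-P)v_j\|=O(\Lambda^{-1}).
$$
It follows that, uniformly in $\xi$, the vectors $Pv_j$ are asymptotically orthonormal and satisfy $(\bD-\bA-\xi)Pv_j=e^{i\xi\cdot x}(\bD-\bA)u_j+o(1)$. By the variational principle, for large $\Lambda$ the $j$-th eigenvalue of $H(\xi)$ is less than $\lambda_j+\eta$ for all $j\leq N$. Integrating over these $\xi$ we obtain
$$
(1-\eta)^{d/2}\omega_d\Lambda^d\sum_{j=1}^N(\lambda_j+\eta-\mu)_-^\gamma\leq R_\gamma(\mu)\leq\rho\,n(2\pi)^dL_{\gamma,d}^\cl\,\mu^{\gamma+d/2}.
$$
We let first $\Lambda\to\infty$ and then $\eta\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Theorem \ref{matrix} and Lemma \ref{transfer} give $\rho_{1,d}\leq1$ for $d\geq\max\{3,C_0^2\}$. Since $\rho_{\gamma,d}$ is at least one and non-increasing in $\gamma$, the first assertion follows. For the second it is enough to show that $R_0\leq(1+Cd^{-1/2})R_0^\cl$.

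Let $0<t\leq1$, $\mu'=(1+t/d)\mu$ and $\delta=\delta(\mu)$. By \eqref{eq:ratio} and \eqref{eq:ybound} we have $-\mu\delta'(\mu)\lesssim\sqrt d\,\delta(\mu)$, and hence $\delta-\delta(\mu')\lesssim d^{-1/2}\delta$. The function $R_1$ is convex with derivative $R_0$. So by \eqref{eq:matrix}, with an absolute constant $C_1$,
$$
(\mu'-\mu)R_0(\mu)\leq R_1(\mu')-R_1(\mu)\leq(1-\delta)\left(R_1^\cl(\mu')-R_1^\cl(\mu)\right)+\frac{C_1\delta}{\sqrt d}\,R_1^\cl(\mu').
$$
Now $R_1^\cl(\mu')-R_1^\cl(\mu)\leq(\mu'-\mu)e^{t/2}R_0^\cl(\mu)$ and $R_1^\cl(\mu')\lesssim d^{-1}\mu R_0^\cl(\mu)$. Therefore
$$
\frac{R_0(\mu)}{R_0^\cl(\mu)}\leq e^{t/2}(1-\delta)+\frac{C_2}{t\sqrt d}\,\delta
$$
with an absolute constant $C_2$. For large $d$ we may take $t=C_2/\sqrt d$, and then the right side is at most $e^{t/2}\leq1+C_2d^{-1/2}$. \qed

\begin{remark}\label{sharp}
Let $d=2m$, and let the field be homogeneous of strength $B$ in each of $m$ orthogonal planes. Along large cubes, $|\Omega|^{-1}\tr(H_\Omega(\bA)-\mu)_-^\gamma$ tends, for $\gamma>0$, to
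$$
\left(\frac B{2\pi}\right)^m\sum_{k\in\N_0^m}\big(B(2k_1+\ldots+2k_m+m)-\mu\big)_-^\gamma .
$$
Divided by $L^\cl_{\gamma,d}\,\mu^{\gamma+m}$, this is the quotient of the Riesz mean of the harmonic oscillator $-\Delta+B^2|x|^2$ in $\R^m$ by its semi-classical value. Helffer and Robert \cite{HeRo} showed that for each $\gamma<1$ this quotient exceeds one for suitable $\mu$. Thus $\rho_{\gamma,d}>1$ for $\gamma<1$ and even $d$. The connection between the two problems is pointed out in \cite{FrLoWe}.
\end{remark}

\begin{remark}
The proof of Lemma \ref{transfer} does not use that the components of $\bA$ commute. Hence Theorem \ref{main} also holds for non-abelian gauge fields, that is, if the $A_j$ take values in the Hermitian $q\times q$ matrices and $|\Omega|$ is replaced by $q|\Omega|$.
\end{remark}

\begin{thebibliography}{AvHeSi}

\bibitem[AiLi]{AiLi} M. Aizenman, E. H. Lieb, \textit{On semi-classical bounds for eigenvalues of Schr\"odinger operators}. Phys. Lett. A \textbf{66} (1978), 427--429.

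\bibitem[AvHeSi]{AvHeSi} J. Avron, I. Herbst, B. Simon, \textit{Schr\"odinger operators with magnetic fields. I. General interactions}. Duke Math. J. \textbf{45} (1978), 847--883.

\bibitem[Be]{Be} F. A. Berezin, \textit{Covariant and contravariant symbols of operators}. Math. USSR Izv. \textbf{6} (1972), 1117--1151.

\bibitem[BrKo]{BrKo} L. G. Brown, H. Kosaki, \textit{Jensen's inequality in semi-finite von Neumann algebras}. J. Operator Theory \textbf{23} (1990), 3--19.

\bibitem[EgKa]{EgKa} T. Eguchi, H. Kawai, \textit{Reduction of dynamical degrees of freedom in the large-$N$ gauge theory}. Phys. Rev. Lett. \textbf{48} (1982), 1063--1066.

\bibitem[ErLoVo]{ErLoVo} L. Erd\H os, M. Loss, V. Vougalter, \textit{Diamagnetic behavior of sums of Dirichlet eigenvalues}. Ann. Inst. Fourier \textbf{50} (2000), 891--907.

\bibitem[FaKo]{FaKo} T. Fack, H. Kosaki, \textit{Generalized $s$-numbers of $\tau$-measurable operators}. Pacific J. Math. \textbf{123} (1986), 269--300.

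\bibitem[Fr]{Fr} R. L. Frank, \textit{Remarks on eigenvalue estimates and semigroup domination}. arXiv:0903.0561 (2009).

\bibitem[FrLoWe]{FrLoWe} R. L. Frank, M. Loss, T. Weidl, \textit{P\'olya's conjecture in the presence of a constant magnetic field}. J. Eur. Math. Soc. \textbf{11} (2009), 1365--1383.

\bibitem[HaPi]{HaPi} U. Haagerup, G. Pisier, \textit{Bounded linear operators between $C^*$-algebras}. Duke Math. J. \textbf{71} (1993), 889--925.

\bibitem[HaHe]{HaHe} E. M. Harrell, L. Hermi, \textit{Differential inequalities for Riesz means and Weyl-type bounds for eigenvalues}. J. Funct. Anal. \textbf{254} (2008), 3173--3191.

\bibitem[HaSt]{HaSt} E. M. Harrell, J. Stubbe, \textit{On trace identities and universal eigenvalue estimates for some partial differential operators}. Trans. Amer. Math. Soc. \textbf{349} (1997), 1797--1809.

\bibitem[HeRo]{HeRo} B. Helffer, D. Robert, \textit{Riesz means of bounded states and semi-classical limit connected with a Lieb--Thirring conjecture. II}. Ann. Inst. H. Poincar\'e Phys. Th\'eor. \textbf{53} (1990), 139--147.

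\bibitem[LaWe]{LaWe} A. Laptev, T. Weidl, \textit{Sharp Lieb--Thirring inequalities in high dimensions}. Acta Math. \textbf{184} (2000), 87--111.

\bibitem[LiYa]{LiYa} P. Li, S.-T. Yau, \textit{On the Schr\"odinger equation and the eigenvalue problem}. Comm. Math. Phys. \textbf{88} (1983), 309--318.

\bibitem[Mo]{Mo} E. Mourre, \textit{Absence of singular continuous spectrum for certain self-adjoint operators}. Comm. Math. Phys. \textbf{78} (1981), 391--408.

\bibitem[P\'o]{Po} G. P\'olya, \textit{On the eigenvalues of vibrating membranes}. Proc. London Math. Soc. \textbf{11} (1961), 419--433.

\bibitem[ReSc]{ReSc} L. Read, M. R. Schulz, \textit{The sharp one-dimensional Lieb--Thirring inequality for the sum of eigenvalues}. arXiv:2609.10478 (2026).

\bibitem[TaWa]{TaWa} Q. Tang, Z. Wang, \textit{Strict Dirichlet P\'olya inequality for simply connected planar domains}. arXiv:2610.13139 (2026).

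\bibitem[VoDyNi]{VoDyNi} D. V. Voiculescu, K. J. Dykema, A. Nica, \textit{Free random variables}. CRM Monograph Series \textbf{1}, Amer. Math. Soc., Providence, RI, 1992.

\end{thebibliography}

\end{document}
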